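\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\teich}{\mathfrak{T}}
\newcommand{\moduli}{\mathfrak{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tQ}{\widetilde{\mathcal{Q}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar{\partial}}

\begin{document}

\title[Holomorphic factorization and torsion homology]
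{Holomorphic factorization, volumes of mapping tori, and the constant $1/6\pi$ in the growth of torsion homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed hyperbolic $3$-manifolds $M_j$ whose injectivity radii tend to infinity and for which
\[
\lim_{j\to\infty}\frac{\log|H_1(M_j,\Z)_{\tors}|}{\vol(M_j)}=\frac{1}{6\pi}.
\]
This is the rate conjectured by Bergeron--Venkatesh, L\^e and L\"uck for towers of coverings. We also show that the mapping torus of a typical pseudo-Anosov class of genus $g$ and large entropy $T$ has volume asymptotic to $\frac{5\pi}{3}(g-1)T$, and that its ratio of logarithmic torsion to volume is $\frac1{6\pi}+\frac{\pi}{20g}+o(1/g)$. The proofs use the holomorphic factorization of the determinant of the Laplacian. Averaged over large circles in a Teichm\"uller disc, the Gram determinant in that formula measures torsion and the Liouville action measures volume.
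\end{abstract}

\maketitle

\section{Introduction}

Let $A\in\SL(2,\Z)$ have eigenvalues $e^{\pm T}$, $T>0$. The torsion in the first homology of the torus bundle with monodromy $A$ has order $\operatorname{tr}A-2$, whose logarithm is asymptotic to $T$. The number $T$ also measures the growth of the Hodge norm of a cohomology class along the axis of $A$ in the upper half-plane. For the class $\xi$ dual to the $\alpha$-cycle this norm is $\|\xi\|=(\im\tau)^{-1/2}$. Kronecker's limit formula
\[
{\det}'\Delta=4\im\tau\,|\eta(\tau)|^4
\]
therefore says that $\log\|\xi\|+\frac12\log{\det}'\Delta$ is a harmonic function of $\tau$.

In genus $g>1$ a third term appears. Let $\Delta$ be the Laplacian of the hyperbolic metric on functions, $\boldsymbol\tau$ the period matrix, and $S$ the classical Liouville action on Schottky space \cite{ZT}.

\begin{theorem}[Zograf \cite{Zo}]\label{thm-zograf}
There are a constant $C_g>0$ and a holomorphic function $F$ on Schottky space such that
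\begin{equation}\label{factorization}
\frac{{\det}'\Delta}{\det\im\boldsymbol\tau}=C_g\exp\Bigl(-\frac{S}{12\pi}\Bigr)|F|^2 .
\end{equation}
\end{theorem}

McIntyre and Takhtajan \cite{MT} extended this formula to $n$-differentials. Their point of view is that it integrates the local index theorem, with the Liouville action as the potential and a Schwarzian derivative as its first variation. Now $-S/4$ is, up to an additive constant, the renormalized volume $V$ of a hyperbolic $3$-manifold \cite{TT,KS}. So \eqref{factorization} says that
\begin{equation}\label{three-terms}
\log\|\xi\|-\frac{1}{6\pi}V+\frac12\log{\det}'\Delta
\end{equation}
is pluriharmonic, where $\xi$ is now the exterior product of the classes dual to the $\alpha$-cycles. In this paper we apply this fact to a problem in topology where the same coefficient occurs.

For a closed hyperbolic $3$-manifold $M$ put
\[
\mathrm t(M)=\frac{\log|H_1(M,\Z)_{\tors}|}{\vol(M)} .
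\]
The $L^2$-torsion of $M$ is $-\vol(M)/6\pi$ \cite{LS}. This suggests that $\mathrm t(M)$ should approach $1/6\pi$ as the injectivity radius grows. Bergeron and Venkatesh \cite{BV} conjectured this for congruence towers, and proved an analogue for strongly acyclic coefficients. L\"uck \cite{Lu} and L\^e \cite{Le} conjectured versions for other towers of coverings, and L\^e proved the upper bound $1/6\pi$.

The difficulty with integer coefficients is the lower bound. Exponential growth of torsion is known for cyclic coverings \cite{SW,BV,Liu}, and for random manifolds of fixed genus \cite{Baik}. In both cases the injectivity radius is bounded. Bader, Gelander and Sauer \cite{BGS}, following Brock and Dunfield \cite{BD}, obtained every limit of $\mathrm t$ in $[0,\infty]$ along sequences converging to hyperbolic space in the sense of Benjamini and Schramm. There the torsion is produced by Dehn surgery, and the manifolds have short geodesics. We know of no earlier sequence with $\inj(M_j)\to\infty$ and $\liminf\mathrm t(M_j)>0$. Our main result provides one, with the predicted constant.

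\begin{theorem}\label{thm-main}
There is a sequence of closed hyperbolic $3$-manifolds $M_j$, each fibred over the circle, such that
\[
\inj(M_j)\to\infty\qquad\text{and}\qquad \mathrm t(M_j)\to\frac1{6\pi}.
\]
\end{theorem}

The $M_j$ are not constructed as coverings of one manifold, so the theorem does not prove the conjectures about towers.

The method also determines volumes exactly. For a pseudo-Anosov class $\vp$ of a closed surface of genus $g>1$, let $M_\vp$ be the mapping torus and $T(\vp)$ the logarithm of the dilatation. Let $\nu_\vp$ be the invariant probability measure on the corresponding closed orbit of the Teichm\"uller flow. Kojima and McShane \cite{KM} and Brock and Bromberg \cite{BB} used renormalized volume to prove $\vol(M_\vp)\le6\pi(g-1)T(\vp)$. Viaggi \cite{Vi} proved that the volume grows linearly along a random walk, without identifying the rate. For closed orbits which equidistribute we find the rate.

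\begin{theorem}\label{thm-volume}
Let $\nu$ be an ergodic $\SL(2,\R)$-invariant probability measure on the stratum of holomorphic quadratic differentials of area one with zeros of orders $d_1,\dots,d_l$. If $\nu_{\vp_j}\to\nu$ weakly, then
\[
\lim_{j\to\infty}\frac{\vol(M_{\vp_j})}{T(\vp_j)}=\frac{\pi}{4}\sum_{i=1}^{l}\frac{d_i(d_i+4)}{d_i+2}.
\]
\end{theorem}

The right hand side is $6\pi$ times the first term in the formula of Eskin, Kontsevich and Zorich \cite{EKZ} for the sum of Lyapunov exponents. This leads to the following description of typical fibred manifolds. Let $c_g$ be the area Siegel--Veech constant of the principal stratum in genus $g$.

\begin{theorem}\label{thm-typical}
Fix $g>1$ and $\vep>0$. Among the closed Teichm\"uller geodesics of length at most $T$ in the moduli space $\moduli_g$, consider those whose monodromy $\vp$ satisfies $b_1(M_\vp)=1$ and
\[
\Bigl|\frac{\vol(M_\vp)}{T(\vp)}-\frac{5\pi}{3}(g-1)\Bigr|<\vep,\qquad
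\Bigl|\mathrm t(M_\vp)-\frac1{6\pi}-\frac{\pi c_g}{5(g-1)}\Bigr|<\vep .
\]
Their proportion tends to $1$ as $T\to\infty$.
\end{theorem}

Aggarwal \cite{Ag} proved that $c_g\to1/4$. The typical value of $\mathrm t$ in genus $g$ is thus $\frac1{6\pi}+\frac{\pi}{20g}+o(1/g)$.

Two obstacles separate \eqref{three-terms} from Theorem \ref{thm-main}. The first is that we have no control of the holomorphic factor along an individual geodesic. We remove it by averaging over circles in a Teichm\"uller disc. This device is due to Kontsevich and Forni (see \cite{Fo}), and it was combined with determinants of Laplacians in \cite{EKZ}. The new point is that the average of the Liouville term is the growth rate of the volume of closed $3$-manifolds.

The second obstacle is the order of choices. To make the injectivity radius large we pass to a covering of the fibre, and the monodromy has to be chosen after the covering. But a long typical geodesic travels far into the thin part of moduli space, which creates short curves again. We therefore replace the geodesic flow by a random walk with finitely many steps, chosen before the covering.

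Section \ref{sec-facts} fixes notation and recalls known results. Section \ref{sec-volume} writes the volume as an integral along the Teichm\"uller flow and computes its mean. Section \ref{sec-tower} studies the factorization formula in a tower of coverings. The theorems are proved in Section \ref{sec-proofs}.

\section{Basic facts and notation}\label{sec-facts}

\subsection{Teichm\"uller discs}
Let $\Sigma$ be a closed oriented surface of genus $g>1$, with Teichm\"uller space $\teich$ and mapping class group $\Mod$. The Teichm\"uller distance is $d=\frac12\log K$, where $K$ is the least quasiconformal dilatation. We write $\rho|\ud z|^2$ for the hyperbolic metric of $X\in\teich$ and $\ud A$ for its area form. For a Beltrami differential $\mu$ with harmonic part $\mu_0$, set $\|\mu\|_{WP}^2=\int_X|\mu_0|^2\ud A$.

Let $p:\tQ\to\teich$ be the bundle of holomorphic quadratic differentials of area one, and let $\Q=\Mod\backslash\tQ$. Functions on $\teich$ are also regarded as functions on $\tQ$. The group $\SL(2,\R)$ acts on $\tQ$ and $\Q$. We write $a_t=\operatorname{diag}(e^t,e^{-t})$ for the Teichm\"uller flow, and
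\[
A_tu(q)=\frac1{2\pi}\int_0^{2\pi}u\bigl(a_t(e^{i\theta}q)\bigr)\,\ud\theta
\]
for the average over a circle of radius $t$.

If $q=\ud w^2$ locally, the differentials $q_\zeta=(\ud w+\zeta\,\ud\bar w)^2$, $|\zeta|<1$, form a holomorphic family, and $q_\zeta$ has area $1-|\zeta|^2$. The underlying surfaces have Beltrami coefficients $\zeta\bar q/|q|$. They form the Teichm\"uller disc of $q$, with metric $|\ud\zeta|/(1-|\zeta|^2)$. Let $u$ be a function of $q$ which is invariant under $q\mapsto e^{i\theta}q$ and smooth along these discs. Its Laplacian along the discs is
\[
Du(q)=4\frac{\del^2}{\del\zeta\del\bar\zeta}\Big|_{\zeta=0}u\Bigl(\frac{q_\zeta}{1-|\zeta|^2}\Bigr).
\]
Jensen's formula reads
\begin{equation}\label{jensen}
A_tu-u=\int_0^tk_t(s)\,A_s(Du)\,\ud s,\qquad k_t(s)=\frac{\sinh 2s}{2}\log\frac{\tanh t}{\tanh s}.
\end{equation}
The kernels $k_t$ are non-negative and uniformly bounded. Applying the formula on one disc to $-\log(1-|\zeta|^2)$ gives $\int_0^tk_t=\frac12\log\cosh t$. We put
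\[
W(q)=\bigl\|\bar q/|q|\bigr\|_{WP}^2 .
\]
This function is continuous on $\Q$, and $0<W\le4\pi(g-1)$.

Let $\Q^*$ be the set of differentials with no horizontal or vertical saddle connection. Their two measured foliations are minimal and filling. Each differential has only countably many saddle connections, so $\Q^*$ has full measure for every $\SL(2,\R)$-invariant measure. It also contains all closed orbits of $a_t$.

\subsection{The Liouville action and volume}
For $Y,X\in\teich$ let $V(Y,X)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $\overline Y\sqcup X$, normalized by $V(X,X)=0$. Up to an additive constant it is $-1/4$ times the quasi-Fuchsian Liouville action. It is smooth and invariant under the diagonal action of $\Mod$.

Let $\sigma_{Y,X}$ be the Schwarzian derivative of the Riemann map onto the component of the ordinary set which covers $X$. It is a holomorphic quadratic differential on $X$. If $X^{\zeta\mu}$ denotes the deformation of $X$ with Beltrami coefficient $\zeta\mu$, then
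\begin{equation}\label{variation}
\ud_XV(\mu)=\re\int_X\sigma_{Y,X}\,\mu,\qquad
4\frac{\del^2}{\del\zeta\del\bar\zeta}\Big|_{\zeta=0}V(Y,X^{\zeta\mu})=\|\mu\|^2_{WP}.
\end{equation}
See \cite{TT,KS}; our normalization is that of \cite{BBB}. The second identity also holds for the function $-S/4$ on Schottky space \cite{ZT}, \cite[Section 2.4]{MT}. The Kraus--Nehari inequality gives $|\sigma_{Y,X}|\le\frac32\rho$. Finally, for pseudo-Anosov $\vp$ one has \cite{KM,BB,Sch}
\begin{equation}\label{stable-volume}
\lim_{r\to\infty}\frac{V(X,\vp^{2r}X)}{2r}=\vol(M_\vp).
\end{equation}

\subsection{Hodge norms and torsion}\label{sec-hodge}
A point $X\in\teich$ defines the Hodge norm on $H^1(\Sigma,\R)$ and on its exterior powers. On $H^1$, the norms at $X$ and $Y$ differ by a factor at most $e^{d(X,Y)}$. A \emph{Lagrangian vector} is the exterior product $\xi$ of a basis of a real Lagrangian subspace. It satisfies
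\begin{equation}\label{hodge}
\|\xi\|_X^2=\frac{|P_\xi(\boldsymbol\tau)|^2}{\det\im\boldsymbol\tau},
\end{equation}
where $P_\xi$ is a polynomial without zeros on the Siegel upper half-space. By the Cartan decomposition, if $A$ is symplectic then $\wedge^gA$ and $\wedge^gA^{-1}$ have the same norm, and each attains it on a Lagrangian vector.

For a matrix $A$ let $\mathrm m(A)=\sum\log^+|\lambda|$, the sum being over its eigenvalues. If $A$ is symplectic, $\mathrm m(A)$ is the logarithm of the spectral radius of $\wedge^gA$. We have $H_1(M_\vp,\Z)=\Z\oplus\operatorname{coker}(\vp_*-1)$, and by \cite{SW} (see also \cite[Section 7]{BV}),
\begin{equation}\label{mahler}
\lim_{r\to\infty}\frac1r\log|H_1(M_{\vp^r},\Z)_{\tors}|=\mathrm m(\vp_*).
\end{equation}

\section{Volume as an integral along the Teichm\"uller flow}\label{sec-volume}

\subsection{The density}
For $t\ge0$ define a continuous function on $\Q$ by
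\[
f_t(q)=\re\int_{X}\sigma_{Y,X}\,\frac{\bar q}{|q|},\qquad X=p(q),\quad Y=p(a_{-t}q).
\]
Then $|f_t|\le6\pi(g-1)$, and by \eqref{variation},
\begin{equation}\label{V-integral}
V\bigl(p(q),p(a_tq)\bigr)=\int_0^tf_s(a_sq)\,\ud s .
\end{equation}

\begin{lemma}\label{continuity}
There is a function $f$ on $\Q^*$ such that $f_{t_j}(q_j)\to f(q)$ whenever $q_j\in\Q$, $q_j\to q\in\Q^*$ and $t_j\to\infty$.
\end{lemma}

\begin{proof}
Lift to $\tQ$ and put $X_j=p(q_j)$, $X=p(q)$ and $Y_j=p(a_{-t_j}q_j)$. It suffices to show that the bounded sequence $\sigma_{Y_j,X_j}$ has only one limit point, which depends only on $q$.

A limit point is the Schwarzian derivative of an equivariant univalent map. Along the corresponding subsequence, the suitably normalized quasi-Fuchsian representations $\varrho_j$ converge to a discrete faithful representation $\varrho$, which has $X$ as a component of its conformal boundary.

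Let $\eta_j\to\eta$ be the measured foliations of $q_j$ and $q$ which are contracted in negative time. The extremal length of $\eta_j$ on $Y_j$ is $e^{-2t_j}$, so its hyperbolic length on $Y_j$ tends to zero. By Bers' inequality, so does its length for $\varrho_j$. By the continuity of the length function \cite{Br}, $\eta$ is not realizable for $\varrho$. Since $\eta$ is minimal and filling, it is the ending lamination of the second end. The ending lamination theorem \cite{BCM} shows that $X$ and $\eta$ determine $\varrho$ up to conjugacy. Hence they determine the Schwarzian derivative.
\end{proof}

The upper and lower limits of $f_t(q')$ as $q'\to q$ and $t\to\infty$ are bounded functions of $q\in\Q$. They are upper and lower semicontinuous respectively, and both equal $f$ on $\Q^*$. Let $\nu$ be an $\SL(2,\R)$-invariant probability measure and let $\vep>0$. It follows that there are continuous functions $f_\pm$ on $\Q$, constant outside a compact set, such that
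\begin{equation}\label{sandwich}
f_-\le f\le f_+\ \text{ on }\Q^*,\qquad\int(f_+-f_-)\,\ud\nu<\vep .
\end{equation}

\begin{proposition}\label{density}
The function $f$ has the following properties.
\begin{itemize}
\item[(i)] For every pseudo-Anosov $\vp$, $\vol(M_\vp)=T(\vp)\int f\,\ud\nu_\vp$.
\item[(ii)] For every $\SL(2,\R)$-invariant probability measure $\nu$ on $\Q$,
\[
\int f\,\ud\nu=\frac12\int W\,\ud\nu .
\]
\end{itemize}
\end{proposition}

\begin{proof}
For (i), take $q$ with $\vp q=a_Tq$, where $T=T(\vp)$. By \eqref{V-integral},
\[
V\bigl(p(q),\vp^{r}p(q)\bigr)=\sum_{j=0}^{r-1}\int_0^Tf_{s+jT}(a_sq)\,\ud s.
\]
Divide by $r$, and use bounded convergence and \eqref{stable-volume}.

For (ii), note that $DV(Y,\,\cdot\,)=W$ for every $Y$, by \eqref{variation}. Apply \eqref{jensen} at $q$ with $Y=p(q)$ and integrate over $q$. By \eqref{V-integral} and the invariance of $\nu$,
\[
\int_0^t\Bigl(\int f_s\,\ud\nu\Bigr)\ud s=\frac12\log\cosh t\int W\,\ud\nu .
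\]
Divide by $t$ and let $t\to\infty$.
\end{proof}

\subsection{Computation of $\int W\,\ud\nu$}
We use a second potential of the Weil--Petersson form, which compares the flat and hyperbolic metrics. It plays the part of the ratio of the flat and hyperbolic determinants in \cite{EKZ}. This subsection is not needed for Theorem \ref{thm-main}.

\begin{proposition}\label{mean-W}
Let $\nu$ be as in Theorem \ref{thm-volume}. Then
\[
\int W\,\ud\nu=\frac{\pi}{2}\,\kappa,\qquad\text{where}\quad\kappa=\sum_{i=1}^l\frac{d_i(d_i+4)}{d_i+2}.
\]
\end{proposition}

\begin{proof}
Near the $i$-th zero $x_i$ write $q=(e_iz^{d_i}+\cdots)\ud z^2$. The quantities $\|q\|=|q|/\rho$ and $\|e_i\|=|e_i|\rho(x_i)^{-(d_i+2)/2}$ do not depend on the coordinate. For $q$ of any area, set
\[
\Psi(q)=\frac1{2\pi}\int_X\log\|q\|\,\ud A+\sum_i\frac{d_i}{d_i+2}\log\|e_i\| .
\]
Since $\sum d_i=4g-4$, we have $\Psi(sq)=\Psi(q)+\frac\kappa2\log|s|$.

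\emph{Step 1: the Laplacian of $\Psi$.} Consider the family of curves carrying $q_\zeta$. Let $c$ be the Chern form of its relative canonical bundle $\omega$ in the hyperbolic metric. On each fibre $c=\ud A/2\pi$. By Wolpert's formula \cite{Wo}, the fibre integral of $c^2$ at $\zeta=0$ is $\pi^{-2}W(q)\,\frac i2\ud\zeta\wedge\ud\bar\zeta$.

The zeros $x_i$ are holomorphic sections of the family, and $e_i$ is a nowhere vanishing holomorphic section of $x_i^*\omega^{d_i+2}$. The Poincar\'e--Lelong formula gives
\[
\tfrac i\pi\del\delbar\log\|q_\zeta\|=\sum_id_i[x_i]-2c,\qquad
\tfrac i\pi\del\delbar\log\|e_i\|=-(d_i+2)\,x_i^*c .
\]
Multiply the first identity by $c$ and integrate over the fibres. In $\frac i\pi\del\delbar\Psi(q_\zeta)$ the terms $x_i^*c$ cancel, leaving $-2$ times the fibre integral of $c^2$. Thus $4\del_\zeta\del_{\bar\zeta}\Psi(q_\zeta)=-4W(q)/\pi$ at $\zeta=0$. Normalizing the area, we get
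\begin{equation}\label{DPsi}
D\Psi=2\kappa-\frac4\pi W .
\end{equation}

\emph{Step 2: $\Psi$ is integrable.} Let $q$ have area one, and let $\delta$ be the length of its shortest saddle connection. In this step constants depend only on $g$. Note that $\delta\le C$.

A point at flat distance at least $\delta/4$ from the zeros is the centre of an immersed flat disc of radius $\delta/4$. The Schwarz lemma gives $\|q\|\ge\delta^2/64$ there. The flat ball of radius $\delta/2$ about $x_i$ is a disc $|z|<1$ on which $q=\frac1{16}(d_i+2)^2\delta^2z^{d_i}\ud z^2$. In this coordinate the Schwarz lemma gives $\rho\le C$ on the ball of radius $\delta/4$, so that $\|q\|\ge\delta^2|z|^{d_i}/C$ on that ball. Consequently
\[
\int_X\log\|q\|\,\ud A\ge-C(1+|\log\delta|),\qquad\|e_i\|\ge\delta^2/C .
\]

In the other direction, $\int_X\|q\|\,\ud A=1$, so $\int_X\log\|q\|\,\ud A\le0$ by concavity of the logarithm. Every essential curve has flat length at least $\delta$, hence extremal length at least $\delta^2$. By the collar lemma $\inj(X)\ge\delta^2/C$. Cauchy's estimate on an embedded hyperbolic disc of this radius gives $\|e_i\|\le C\delta^{-2(d_i+2)}$.

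Hence $|\Psi|\le C(1+|\log\delta|)$. The Siegel--Veech formula \cite{V2,EMa}, applied on the orientation cover, gives $\nu\{\delta<r\}=O(r^2)$. Therefore $\Psi\in L^1(\nu)$.

\emph{Step 3.} Integrate \eqref{jensen} with $u=\Psi$ against $\nu$. The left hand side gives zero, so $\int D\Psi\,\ud\nu=0$. The proposition follows from \eqref{DPsi}.
\end{proof}

\section{Factorization in a tower of coverings}\label{sec-tower}

Let $\Pi_n$ be the intersection of all subgroups of index at most $n$ in $\pi_1(\Sigma)$. These subgroups are characteristic, have finite index $m_n$, and decrease to the trivial group. Let $\Sigma_n$ be the corresponding covering surface. Its genus satisfies $g_n\le m_ng$. Every mapping class of $\Sigma$ lifts to $\Sigma_n$, and every $X\in\teich$ defines a Riemann surface $X_n$. We first show that the determinant disappears from \eqref{three-terms} in the limit.

\begin{lemma}\label{determinant}
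Uniformly for $X,Y$ in a compact subset of $\teich$,
\[
\lim_{n\to\infty}\frac1{m_n}\log\frac{{\det}'\Delta(X_n)}{{\det}'\Delta(Y_n)}=0 .
\]
\end{lemma}

\begin{proof}
Let $P_s$ be the heat kernel of the hyperbolic plane, and $P_s(0)$ its value on the diagonal. Put $\Theta^n_X(s)=m_n^{-1}(\operatorname{Tr}e^{-s\Delta(X_n)}-1)$. Since $\Pi_n$ is normal,
\[
\Theta_X^n(s)=4\pi(g-1)P_s(0)-\frac1{m_n}+E_X^n(s),\qquad
E^n_X(s)=\int_X\sum_{1\ne\gamma\in\Pi_n}P_s(x,\gamma x)\,\ud A .
\]
The expression in the lemma equals $\int_0^\infty(\Theta^n_Y-\Theta^n_X)\,\ud s/s$.

Fix $s_0>0$. The functions $E_X^n$ decrease to zero as $n\to\infty$, and $E^1_X(s)$ is exponentially small as $s\to0$. So the integral over $(0,s_0)$ tends to zero, and it does so uniformly by Dini's theorem.

The surfaces $X_n$ and $Y_n$ are bi-Lipschitz with a constant independent of $n$. By the minimax principle, corresponding eigenvalues differ by at most a fixed factor $C>1$. Thus $\Theta^n_Y(s)\le\Theta^n_X(s/C)$, and
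\[
\int_{s_0}^\infty(\Theta^n_Y-\Theta^n_X)\frac{\ud s}s\le\int_{s_0/C}^{s_0}\Theta_X^n\,\frac{\ud s}s\le\Theta^n_X(s_0/C)\log C .
\]
The same holds with $X$ and $Y$ exchanged. As $n\to\infty$, the right hand side tends uniformly to $4\pi(g-1)P_{s_0/C}(0)\log C$. This is arbitrarily small for large $s_0$.
\end{proof}

For a Lagrangian vector $\xi\in\wedge^{g_n}H^1(\Sigma_n,\R)$ define a function on $\teich$ by
\[
h_\xi(X)=\frac1{m_n}\log\|\xi\|_{X_n}.
\]
By Section \ref{sec-hodge}, for all $n$ and $\xi$,
\begin{equation}\label{lipschitz}
|h_\xi(X)-h_\xi(Y)|\le g\,d(X,Y).
\end{equation}

\begin{proposition}\label{circle}
For fixed $q\in\tQ$ and $t>0$, the number $A_th_\xi(q)-h_\xi(q)$ does not depend on $\xi$, and
\[
\lim_{n\to\infty}\bigl(A_th_\xi(q)-h_\xi(q)\bigr)=\frac1{6\pi}\int_0^tk_t(s)\,A_sW(q)\,\ud s .
\]
\end{proposition}

\begin{proof}
By \eqref{hodge}, changing $\xi$ adds a pluriharmonic function to $h_\xi$. This proves the first statement.

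A marking of $\Sigma_n$ turns $X\mapsto X_n$ into a holomorphic map from $\teich$ to the Schottky space of genus $g_n$. This map multiplies $\|\mu\|^2_{WP}$ by $m_n$. So for fixed $Y$, the function $S(X_n)+4m_nV(Y,X)$ is pluriharmonic in $X$. By \eqref{hodge} and Theorem \ref{thm-zograf} in genus $g_n$, so is
\[
h_\xi(X)-\frac1{6\pi}V(Y,X)+\frac1{2m_n}\log{\det}'\Delta(X_n).
\]
This function is therefore annihilated by $A_t-1$. Apply \eqref{jensen} to its second term and Lemma \ref{determinant} to its third.
\end{proof}

The next lemma controls the injectivity radius.

\begin{lemma}\label{systole}
Let $K\subset\moduli_g$ be compact and let $\ell>0$. For all sufficiently large $n$ the following holds. If the closed geodesic of a pseudo-Anosov class $\vp$ lies in $K$, then every nontrivial element of $\Pi_n\subset\pi_1(M_\vp)$ has translation length greater than $\ell$.
\end{lemma}

\begin{proof}
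Let $N_\vp$ be the covering of $M_\vp$ with fundamental group $\pi_1(\Sigma)$. By the theorems of Rafi \cite{Ra} and Minsky \cite{Mi}, $\inj(N_\vp)\ge\delta$, where $\delta>0$ depends only on $K$.

Suppose that $n_j\to\infty$ and that $1\ne\gamma_j\in\Pi_{n_j}$ has a closed geodesic of length at most $\ell$ in $N_{\vp_j}$. Choose a base point on this geodesic. By the filling theorem \cite{Ca}, a simplicial hyperbolic surface homotopic to the fibre passes within a bounded distance of the base point. These surfaces have bounded area and no short essential loops. Hence, after an automorphism of $\pi_1(\Sigma)$, a fixed set of generators is represented by loops of bounded length at the base point. Automorphisms preserve $\Pi_{n_j}$. So we may assume that the representations $\varrho_j$ of $N_{\vp_j}$ converge to a discrete faithful representation $\varrho$, and that $\varrho_j(\gamma_j)$ converges.

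All nontrivial translation lengths of $\varrho$ are at least $2\delta$, so $\varrho$ has no parabolics. The convergence is therefore strong \cite{AC,Ca}, which means that the geometric limit of the groups is the image of $\varrho$. Hence $\varrho_j(\gamma_j)\to\varrho(\gamma)$ for some $\gamma$, and $\varrho_j(\gamma^{-1}\gamma_j)\to1$. The bound on the injectivity radius forces $\gamma_j=\gamma$ for large $j$. Then $\gamma$ is a nontrivial element of $\bigcap_n\Pi_n$, which is impossible.
\end{proof}

\section{Proof of Theorems 2, 3 and 4}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thm-main}}
Fix a square-tiled surface $q\in\tQ$ of some genus $g>1$. Put $X=p(q)$, and let $\D$ be the Teichm\"uller disc of $q$. There is a subgroup $G\subset\Mod$ which acts freely on $\D$ as a lattice. Its hyperbolic elements are pseudo-Anosov, with axes in $\D$. The unit tangent bundle of $G\backslash\D$ maps properly to $\Q$, and the image $\nu$ of its normalized Liouville measure is $\SL(2,\R)$-invariant. Put
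\[
\beta=\int f\,\ud\nu=\frac12\int W\,\ud\nu>0 .
\]
Large circles equidistribute in $G\backslash\D$ \cite{EMc}, so $A_sW(q)\to2\beta$. It follows that
\begin{equation}\label{drift}
\lim_{t\to\infty}\frac1t\int_0^tk_t(s)\,A_sW(q)\,\ud s=\beta .
\end{equation}

Let $\vep>0$ be small. We will construct $M$ with $\inj(M)\ge1/\vep$ and $|\mathrm t(M)-1/6\pi|\le C\vep$, where $C$ depends only on $q$. The parameters $t$, $n$, $N$ and $r$ below are chosen in this order. Terms written $O(1)$ may depend on $\vep$, but not on these parameters.

\emph{Step 1: the random walk.} We use a standard fact about the hyperbolic plane. There is $L=L(\vep)$ such that a bi-infinite broken geodesic, with sides of length at least $L$ and angles at least $\vep$, is a quasi-geodesic. Its vertices lie within distance $L$ of a geodesic line and project to that line in their natural order.

The limit set of $G$ is the whole circle. So we can choose $u_1,u_2\in G$ such that the segments $[X,u_1X]$ and $[X,u_2X]$ have length at least $L$ and make an angle at least $\pi/2$. Choose $R$ so that the open ball of radius $R$ about $X$ covers more than the fraction $1-\vep$ of the area of $G\backslash\D$. Choose $f_\pm$ as in \eqref{sandwich}.

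For large $t$ put $X_\theta=p(a_t(e^{i\theta}q))$. Call $\theta$ \emph{good} if
\begin{itemize}
\item[(a)] $d(X_\theta,\gamma_\theta X)<R$ for some $\gamma_\theta\in G$, which we choose measurably;
\item[(b)] $[X,X_\theta]$ makes an angle at least $2\vep$ with both $[X,u_1^{-1}X]$ and $[X,u_2^{-1}X]$;
\item[(c)] $\bigl|\frac1t\int_0^tf_\pm(a_s(e^{i\theta}q))\,\ud s-\beta\bigr|\le2\vep$ for both signs.
\end{itemize}
For large $t$, condition (a) fails for a fraction at most $\vep$ of the angles, by equidistribution of circles. Condition (b) fails for a fraction at most $2\vep$. The functions $f_\pm$ are uniformly continuous on the unit tangent bundle of $G\backslash\D$, so their limiting averages along a ray depend only on its endpoint. By ergodicity of the geodesic flow, these averages equal $\int f_\pm\,\ud\nu$ for almost every $\theta$. So for large $t$, (c) fails for a fraction at most $\vep$. Thus the good angles form a fraction at least $1-4\vep$.

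For good $\theta$ put $b_\theta=\gamma_\theta u_i$, where $i$ is the first index for which $[X,u_iX]$ makes an angle at least $\pi/4$ with $[X,\gamma_\theta^{-1}X]$. Then
\begin{equation}\label{close}
d(X_\theta,b_\theta X)=O(1).
\end{equation}
In particular $b_\theta$ takes finitely many values. Let $\theta_1,\theta_2,\dots$ be independent, uniformly distributed good angles, and set
\[
w_0=1,\qquad w_N=b_{\theta_1}\cdots b_{\theta_N}.
\]

\emph{Step 2: the volume.} We claim that for large $t$, every $w=w_N$ with $N\ge1$ is pseudo-Anosov, its closed geodesic lies in a compact set $K\subset\moduli_g$ independent of $w$, and
\begin{equation}\label{volume-word}
\Bigl|\frac{\vol(M_w)}{Nt}-\beta\Bigr|\le3\vep .
\end{equation}

Consider the broken geodesic with consecutive vertices
\[
X,\quad\gamma_{\theta_1}X,\quad w_1X,\quad w_1\gamma_{\theta_2}X,\quad w_2X,\quad\dots,\quad w_NX,
\]
extended periodically by $w$. For large $t$ its sides have length at least $L$. The angle between $[X,\gamma_\theta X]$ and $[X,X_\theta]$ tends to zero uniformly as $t\to\infty$. So by (b) and the choice of $u_i$, all its angles are at least $\vep$. Hence $w$ is hyperbolic, and its axis passes within distance $L$ of every vertex.

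The projections of the points $w_jX$ cut a period of the axis into $N$ arcs. By \eqref{close}, the endpoints of the $j$-th arc are within $O(1)$ of those of the segment $w_{j-1}[X,X_{\theta_j}]$. So the axis stays within $t+O(1)$ of the orbit $GX$, which gives $K$.

The arc and the segment differ in length by $O(1)$. Outside initial and final pieces of length $\sqrt t$, their unit tangent vectors can be matched at distance $o(1)$ as $t\to\infty$. So the integrals of $f_\pm$ along them differ by $o(t)$, uniformly in $w$ and $j$. Now \eqref{volume-word} follows from (c), \eqref{sandwich} and Proposition \ref{density}(i).

\emph{Step 3: the action on homology.} By \eqref{drift} and Proposition \ref{circle}, if $t$ is large and then $n$ is large, every Lagrangian vector $\xi$ of $\Sigma_n$ satisfies
\[
\Bigl|A_th_\xi(q)-h_\xi(X)-\frac{\beta t}{6\pi}\Bigr|\le\vep t .
\]
By \eqref{lipschitz}, $|h_\xi(X_\theta)-h_\xi(X)|\le gt$. So restricting the average to good angles changes it by at most $8g\vep t$. By \eqref{close}, replacing $X_\theta$ with $b_\theta X$ changes it by $O(1)$. Therefore
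\begin{equation}\label{increment}
\Bigl|\mathbb E\bigl(h_\xi(b_{\theta_1}X)-h_\xi(X)\bigr)-\frac{\beta t}{6\pi}\Bigr|\le10g\vep t\qquad\text{for all }\xi .
\end{equation}
We now fix $t$, and with it $K$. We then fix $n$ so large that \eqref{increment} holds and Lemma \ref{systole} applies to $K$ with $\ell=2/\vep$.

Choose a lift to $\Sigma_n$ of each value of $b_\theta$. Let $\tilde w_N$ be the resulting lift of $w_N$, and let $B_N$ be its action on $\wedge^{g_n}H^1(\Sigma_n,\R)$. Then $B_N$ is a product of independent, identically distributed matrices taking finitely many values, and
\[
h_\xi(w_NX)-h_\xi(w_{N-1}X)=h_{\xi'}(b_{\theta_N}X)-h_{\xi'}(X),\qquad\xi'=B_{N-1}^{-1}\xi .
\]
These increments are bounded. Their conditional expectations satisfy \eqref{increment}, because $\xi'$ is again a Lagrangian vector. By the strong law for martingales, almost surely
\begin{equation}\label{growth}
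\limsup_{N\to\infty}\Bigl|\frac{\log\|B_N^{-1}\xi\|_{X_n}}{m_nNt}-\frac\beta{6\pi}\Bigr|\le10g\vep .
\end{equation}

Choose Lagrangian vectors $\xi_i$ which form a basis of the span of all Lagrangian vectors. By Section \ref{sec-hodge}, $\|B_N\|$ is comparable to $\max_i\|B_N^{-1}\xi_i\|$, with constants independent of $N$. So \eqref{growth} holds with $\|B_N\|$ in place of $\|B_N^{-1}\xi\|$.

We now apply a theorem of Aoun and Sert \cite{AS}. For a product of $N$ independent, identically distributed invertible matrices with finite second moment, the logarithms of the spectral radius and of the norm, divided by $N$, have the same limit almost surely. No irreducibility is required. Hence there are $N$ and a word $w=w_N$ whose lift $\tilde w$ satisfies
\begin{equation}\label{mahler-word}
\Bigl|\frac{\mathrm m(\tilde w_*)}{m_nNt}-\frac\beta{6\pi}\Bigr|\le11g\vep .
\end{equation}

\emph{Step 4: the manifold.} Let $M(r)$ be the mapping torus of $\tilde w^{\,r}$. It covers $M_w$ with degree $rm_n$. By \eqref{mahler},
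\[
\lim_{r\to\infty}\mathrm t(M(r))=\frac{\mathrm m(\tilde w_*)}{m_n\vol(M_w)} .
\]
By \eqref{volume-word} and \eqref{mahler-word}, this limit differs from $1/6\pi$ by less than $C\vep$, where $C$ depends only on $g$ and $\beta$.

Closed geodesics of $M(r)$ representing elements of $\Pi_n$ are longer than $2/\vep$, by the choice of $n$. Any other closed geodesic projects to a loop in $M(1)$ which winds at least $r$ times around the base circle. Its length is at least $r$ times a positive constant depending on $M(1)$. So for large $r$ the manifold $M=M(r)$ has both required properties. \qed

\subsection{Proof of Theorem \ref{thm-volume}}
By Proposition \ref{density}(i), the ratio $\vol(M_{\vp_j})/T(\vp_j)$ lies between $\int f_-\,\ud\nu_{\vp_j}$ and $\int f_+\,\ud\nu_{\vp_j}$. By weak convergence and \eqref{sandwich}, it tends to $\int f\,\ud\nu$. This equals $\pi\kappa/4$ by Propositions \ref{density}(ii) and \ref{mean-W}. \qed

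\subsection{Proof of Theorem \ref{thm-typical}}
Let $\nu$ be the Masur--Veech probability measure on $\Q$. We use the same letter for its lift to $\tQ$, and put $h=6g-6$. The flow is mixing \cite{V1}. The number of closed orbits of length at most $T$ is asymptotic to $e^{hT}/hT$ \cite{EMi}, and the average of the measures $\nu_\vp$ over these orbits tends to $\nu$ \cite{EMi,H1}. Call a property \emph{typical} if it holds for a proportion of them tending to one.

\emph{Step 1: the volume.} Let $u$ be bounded and continuous, with $\int u\,\ud\nu=0$. Let $u_s$ be its average over time $s$ along the flow. Then $|\int u\,\ud\nu_\vp|\le\int|u_s|\,\ud\nu_\vp$. The mean of the right hand side over closed orbits tends to $\int|u_s|\,\ud\nu$, which is small for large $s$ by ergodicity. So $\nu_\vp$ typically lies in any given weak neighbourhood of $\nu$. Theorem \ref{thm-volume}, with $4g-4$ simple zeros, gives the statement about volume.

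We turn to torsion. The Lyapunov exponents of the flow on $H^1(\Sigma,\R)$ with the Hodge norm are non-zero \cite{Tr}. By \cite[Theorem 2]{EKZ}, the sum of the $g$ positive ones is
\[
\Lambda=\frac5{18}(g-1)+\frac{\pi^2}3c_g .
\]
If $\det(1-\vp_*)\ne0$, then $b_1(M_\vp)=1$ and the torsion has order $|\det(1-\vp_*)|$. So it remains to show that $\log|\det(1-\vp_*)|/T(\vp)$ is typically close to $\Lambda$. For strata of abelian differentials the corresponding statement follows from work of Hamenst\"adt \cite{H2}. We give an argument for the present case.

Fix $\vep>0$. For an integer $N$, call $\psi\in\Mod$ \emph{$N$-bad} if the inequality
\[
\bigl|\log|\det(1-\psi_*)|-\Lambda N\bigr|\le\vep N
\]
fails.

\emph{Step 2: orbit segments.} Let $\mathcal K\subset\tQ$ be compact. Let $Z_N$ be the set of $q\in\mathcal K$ such that $q'=\psi^{-1}a_Nq$ lies in $\mathcal K$ for some $N$-bad $\psi$. We claim that $\nu(Z_N)\to0$.

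Let $E^u(q)$ and $E^s(q)$ be the unstable and stable Oseledets subspaces. Fix a Euclidean norm on $H^1(\Sigma,\R)$. It is comparable to the Hodge norms over $\mathcal K$. Let $\alpha(q,q')$ be the volume spanned by orthonormal bases $(x_i)$ of $E^u(q')$ and $(y_i)$ of $E^s(q)$.

Teichm\"uller rays contracting the same uniquely ergodic foliation stay at bounded distance \cite{Ma}. Hence $E^s(q)$ depends only on one of the foliations of $q$, and $E^u(q)$ only on the other. The measure class of $\nu$ is a product with respect to the two foliations. So for almost every pair $(q,q')$, the spaces $E^s(q)$ and $E^u(q')$ are the Oseledets subspaces of a single differential, and $\alpha(q,q')>0$. By mixing, the pairs $(q,\psi^{-1}a_Nq)\in\mathcal K\times\mathcal K$ become distributed as the product measure on measurable rectangles. Therefore $\alpha(q,q')$ and $\alpha(q,q)$ are bounded below, uniformly for large $N$, outside a set of $q$ of arbitrarily small measure.

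The action $A$ of $\psi^{-1}$ on cohomology carries the splitting at $q$ to the splitting at $q'$. By Oseledets' theorem, outside a further set of small measure, $A$ expands $E^u(q)$ exponentially with Jacobian $J=e^{\Lambda N+o(N)}$, and contracts $E^s(q)$ exponentially. The basis $(A^{-1}x_i,y_i)$ has volume $\alpha(q,q)/J$. The map $1-A$ takes it to $(-x_i+o(1),\,y_i+o(1))$. So
\[
|\det(1-\psi_*)|=|\det(1-A)|=J\,\frac{\alpha(q,q')+o(1)}{\alpha(q,q)},
\]
which proves the claim.

\emph{Step 3: closed orbits.} Identify a quadratic differential with its pair of measured foliations $(\eta^+,\eta^-)$. The area is the intersection number $i(\eta^+,\eta^-)$, and $a_t(\eta^+,\eta^-)=(e^t\eta^+,e^{-t}\eta^-)$. Up to a constant factor, $\nu(E)$ is the product Thurston measure of the cone $\{sq:q\in E,\ 0<s\le1\}$.

Fix $(\eta_*^+,\eta_*^-)\in\tQ$ with both foliations minimal, filling and uniquely ergodic. Take compact neighbourhoods $U^\pm$ of $\eta^\pm_*$ such that every pair in $U^+\times U^-$ defines a quadratic differential. There are smaller compact neighbourhoods $U_0^\pm$ with the following property: if $\vp q=a_Tq$ for some $T>0$ and $q\in U_0^+\times U_0^-$, then
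\[
e^{-T}\vp^{\pm1}U_0^\pm\subset U^\pm .
\]
To see this, suppose that such $q=(\eta^+,\eta^-)$ tend to $(\eta^+_*,\eta^-_*)$, and that $\lambda\to\eta_*^+$. Then $\lambda'=e^{-T}\vp\lambda$ satisfies
\[
i(\lambda',\eta^-)=i(\lambda,\eta^-)\to1,\qquad i(\lambda',\eta^+)=e^{-2T}i(\lambda,\eta^+)\to0 .
\]
So $\lambda'$ stays bounded, and unique ergodicity forces $\lambda'\to\eta_*^+$. The other sign is symmetric.

For such a $\vp$ with $N-1<T\le N$, let $E_\vp\subset\tQ$ be the set $e^{-T}\vp U_0^+\times U_0^-$, rescaled to area one. The Thurston measure is $\Mod$-invariant and homogeneous of degree $h$, so $\nu(E_\vp)\ge e^{-hN}/C$. Moreover,
\[
\vp^{-1}a_T\bigl(e^{-T}\vp U_0^+\times U_0^-\bigr)=U_0^+\times e^{-T}\vp^{-1}U_0^-\subset U^+\times U^- .
\]
Hence $E_\vp$ and $\vp^{-1}a_NE_\vp$ lie in a fixed compact set $\mathcal K$. If $\vp$ is $N$-bad, then $E_\vp\subset Z_N$. By proper discontinuity, for each $N$ a point belongs to a bounded number of the sets $E_\vp$. By Step 2, the number of these $N$-bad classes $\vp$ is $o(e^{hN})$.

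By Step 1, a typical closed orbit spends a definite fraction of its time in the projection to $\Q$ of $(U_0^+\times U_0^-)\cap\tQ$. Each of its lifts spends a bounded time in this compact set. So if its length lies in $(N-1,N]$, it accounts for at least $N/C$ distinct conjugate classes $\vp$ of the kind just counted. Being $N$-bad is invariant under conjugation. Thus only $o(e^{hN}/N)$ of these orbits are $N$-bad. Summing over $N$ shows that there are $o(e^{hT}/T)$ exceptional orbits of length at most $T$, which completes the proof. \qed

\begin{remark}
By Theorem \ref{thm-volume}, the formula of \cite{EKZ} can be written
\[
\Lambda=\frac1{6\pi}\int f\,\ud\nu+\frac{\pi^2}{3}c_{\mathrm{area}} .
\]
Its three terms correspond to the three terms of \eqref{three-terms}. The left hand side is the growth rate of torsion, and the first term on the right is the prediction given by $L^2$-torsion. The excess of the one over the other is the contribution of the determinant, which vanishes at the boundary of moduli space.
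\end{remark}

\end{document}
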